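\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Rem}{Remark}
\newcommand{\mb}{\mathbb}
\numberwithin{equation}{section}

\title{The Yamabe flow on complete manifolds\\ of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the Yamabe flow from a complete manifold of bounded Ricci curvature exists for all time. A singularity forms exactly when arbitrarily large balls carry conformal metrics that dominate the initial metric and have uniformly positive scalar curvature. An elliptic invariant gives the singular time up to a factor of two. We also characterize uniform convergence to a scalar flat metric and, for bounded geometry, to a metric of constant negative scalar curvature. It follows that if a metric of bounded geometry is bi-Lipschitz to a Cartan--Hadamard manifold, then the flow is immortal, and it solves the Yamabe problem unless some pointed limit is conformally Ricci flat. For metrics bi-Lipschitz to hyperbolic $3$-space there are no exceptions.
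\end{abstract}

\section{Introduction}

This article asks for which complete manifolds $(M^n,g_0)$, $n\geq3$, the Yamabe flow
\begin{equation}\label{flow}
\frac{\partial g}{\partial t}=-R_g\,g,\qquad g(0)=g_0,
\end{equation}
exists for all time, and for which it converges. On a closed manifold the sign of the Yamabe constant decides both questions \cite{Ham,Ye}. If it is positive the flow dies in finite time, with the limiting shape described in \cite{SS,Br}. If it is zero the flow converges to a scalar flat metric. If it is negative then $g(t)/t$ converges to a metric of scalar curvature $-1$.

For noncompact manifolds, the known results give sufficient conditions for long-time existence. Ma--An \cite{MA}, Ma \cite{Ma} and Schulz \cite{Sc1,Sc2} assume a sign for the scalar curvature of $g_0$ or of a background metric; see also \cite{CHV}. The fullest picture is for asymptotically flat manifolds. There Chen and Wang \cite{CW}, building on Cheng--Zhu \cite{CZ}, showed that the flow is immortal and converges exactly when the Yamabe constant is positive. Carron--Chen--Wang \cite{CCW} found the rescaled limits in the other cases. By contrast, conformally flat metrics on $\mb R^n$ with a cylindrical end become singular in finite time \cite{DS,CDK}. They have the same Yamabe constant as the flat metric, so this constant cannot be the general criterion.

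We give necessary and sufficient conditions that involve no asymptotic model and no sign assumption. They have consequences for the Yamabe problem on noncompact manifolds, which asks for a complete conformal metric of constant scalar curvature and is not always solvable \cite{Jin}. The existence theorems in the negative case \cite{AM,ACF,HN} typically require negative scalar curvature near infinity. We obtain solutions from the large-scale shape of the manifold instead.

\subsection{Main results}

Throughout, $(M^n,g_0)$ is smooth, connected and complete, with \emph{bounded Ricci curvature}. We write
\[
a=\frac{4(n-1)}{n-2},\qquad N=\frac{n+2}{n-2},\qquad L=-a\Delta_{g_0}+R_{g_0},
\]
so that $W^{N-1}g_0$ has scalar curvature $W^{-N}LW$. A solution of \eqref{flow} is \emph{regular} if on each compact time interval $C^{-1}g_0\leq g(t)\leq Cg_0$ for some $C$. There is a unique maximal regular solution (Proposition \ref{short}). We call it the Yamabe flow and denote its interval of existence by $[0,T)$. If $T<\infty$, the scalar curvature is unbounded as $t\to T$.

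Let $\sigma(g_0)\geq0$ be the supremum of those $s>0$ for which the inequality
\begin{equation}\label{sigma}
LW\geq s\,(1+W^N)
\end{equation}
has positive smooth solutions on balls of arbitrarily large radius. The centers may vary, and $\sigma(g_0)=0$ if there is no such $s$.

\begin{Thm}\label{life}
\begin{enumerate}[(1)]
\item We have $T<\infty$ if and only if, for some $s>0$, there are balls of arbitrarily large radius that carry a conformal metric $\tilde g\geq g_0$ with $R_{\tilde g}\geq s$.
\item In every dimension,
\[
\frac1{2\sigma(g_0)}\leq T\leq\frac1{\sigma(g_0)}.
\]
\end{enumerate}
\end{Thm}

This plays the role that the formula for the maximal existence time \cite{TZ,LZ} plays for the K\"ahler--Ricci flow. It implies, for instance, that $T=\infty$ whenever $M$ is noncompact and $\limsup_{x\to\infty}R_{g_0}\leq0$ (Corollary \ref{decay}). That case includes the asymptotically flat manifolds.

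We turn to convergence. Conformal metrics $g_t$ \emph{converge uniformly} to $g_\infty$ if the ratio $g_t/g_\infty$ tends to $1$ uniformly on $M$.

\begin{Thm}\label{zero}
\begin{enumerate}[(1)]
\item We have $T=\infty$ and $C^{-1}g_0\leq g(t)\leq Cg_0$, with $C$ independent of $t$, if and only if $[g_0]$ contains a scalar flat metric uniformly equivalent to $g_0$.
\item Let $g_\infty=h^{N-1}g_0$ be uniformly equivalent to $g_0$. The flow is immortal and converges uniformly to $g_\infty$ if and only if $g_\infty$ is scalar flat and
\begin{equation}\label{mean}
\frac1\tau\int_0^\tau e^{t\Delta_{g_\infty}}(h^{-N})\,dt\longrightarrow1\quad\text{uniformly on $M$ as }\tau\to\infty.
\end{equation}
\end{enumerate}
\end{Thm}

On an asymptotically flat manifold with positive Yamabe constant one can take $h\to1$ at infinity. Then \eqref{mean} is automatic, and we recover the uniform convergence of \cite{CW}, though not its weighted rates. In general \eqref{mean} is a real restriction. For the metric $(2+\sin\log(1+|x|^2))^{N-1}|dx|^2$ on $\mb R^n$ it fails for every choice of $g_\infty$.

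For the remaining results we assume \emph{bounded geometry}: the injectivity radius is positive, and the curvature and each of its derivatives are bounded. Regular flows then have bounded curvature on compact time intervals, by the standard parabolic estimates, so $T$ is the first singular time in the usual sense. A \emph{limit} of $M$ is a smooth pointed Cheeger--Gromov limit of $(M,g_0,x_j)$ for some sequence $x_j$. In particular $M$ is a limit of itself.

\begin{Thm}\label{neg}
If $(M,g_0)$ has bounded geometry, the following are equivalent.
\begin{enumerate}[(a)]
\item $T=\infty$ and $g(t)/t$ converges uniformly to a metric $g_\infty$.
\item $[g_0]$ contains a metric of scalar curvature $-1$ uniformly equivalent to $g_0$.
\item No limit $(X,g)$ of $M$ carries a conformal metric $\tilde g\geq g$ with $R_{\tilde g}\geq0$.
\end{enumerate}
The metric in (b) is then unique and equal to $g_\infty$, and
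\[
(t+C^{-1})g_\infty\leq g(t)\leq(t+C)g_\infty.
\]
\end{Thm}

Theorems \ref{life} and \ref{neg} turn obstructions to positive scalar curvature into existence and convergence theorems. The following is a uniform version of a notion of Gromov \cite{Gr}.

\begin{Def}
An oriented manifold $(M,g_0)$ is \emph{uniformly hypereuclidean} if there is a function $\mu(r)\to\infty$ with the following property. For every $x\in M$ there is a $1$-Lipschitz map $F_x:M\to\mb R^n$ of nonzero degree with $F_x(x)=0$ and $|F_x(y)|\geq\mu(d(x,y))$.
\end{Def}

A manifold bi-Lipschitz to a Cartan--Hadamard manifold is spin and uniformly hypereuclidean, as the inverse exponential maps show.

\begin{Thm}\label{large}
Let $(M^n,g_0)$ be spin, uniformly hypereuclidean and of bounded geometry.
\begin{enumerate}[(1)]
\item The Yamabe flow exists for all time.
\item If no limit of $M$ is conformal to a Ricci flat metric, then $g(t)/t$ converges uniformly to a complete metric of scalar curvature $-1$.
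\item If $\sup_x\operatorname{Vol}B(x,r)=e^{o(r)}$, for example if $M$ is bi-Lipschitz to $\mb R^n$, then the converse of (2) also holds.
\end{enumerate}
\end{Thm}

In dimension three we can remove the exception in (2) for manifolds that are large enough. Recall that $M$ is \emph{uniformly contractible} if for each $r$ there is $r'$ such that every $B(x,r)$ is contractible in $B(x,r')$.

\begin{Thm}\label{three}
Let $(M^3,g_0)$ be uniformly contractible and of bounded geometry. Suppose that for some $d>3$ all bounded smooth domains satisfy $\operatorname{Vol}(\Omega)^{1-1/d}\leq C\operatorname{Area}(\partial\Omega)$. Then the Yamabe flow is immortal, and $g(t)/t$ converges uniformly to a complete metric of scalar curvature $-1$.
\end{Thm}

Uniform contractibility and the isoperimetric inequality are bi-Lipschitz invariant. By \cite{CS} they hold with $d=4$ in the five aspherical, nonflat Thurston geometries. This gives:

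\begin{Cor}\label{thurston}
Every metric of bounded geometry that is bi-Lipschitz to $\mb H^3$, $\mb H^2\times\mb R$, $\widetilde{SL_2}$, $\mathrm{Nil}$ or $\mathrm{Sol}$ is conformal to a complete metric of constant scalar curvature. The rescaled Yamabe flow converges uniformly to such a metric.
\end{Cor}

Here the scalar curvature of $g_0$ may change sign outside every compact set. We do not know whether Corollary \ref{thurston} extends to $\mb H^n$ for $n\geq4$ without the hypothesis in Theorem \ref{large}(2).

\subsection{The main technical estimates}

The central observation is that a suitable time average of a dying flow has positive scalar curvature. A singularity may occur only at spatial infinity, but a Harnack inequality shows that the flow is then almost dead on large balls. This yields the following.

\begin{Prop}\label{average}
Suppose $T<\infty$ and $0<s<1/(2T)$. There is a constant $C$ such that for every $r>0$ one can find $x\in M$ and a smooth function $W$ on $M$, with $C^{-1}\leq W\leq C$, that satisfies \eqref{sigma} on $B(x,r)$.
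\end{Prop}

The opposite bound for $T$ comes from a comparison argument for the time integral of the conformal factor. For the negative case we prove an alternative.

\begin{Prop}\label{alt}
Suppose $(M,g_0)$ has bounded geometry and Theorem \ref{neg}(b) fails. Then there are a limit $(X,g)$, a constant $b\geq0$ and a smooth function $h\geq1$ on $X$ such that $L_gh=b$ and $|\nabla^kh|\leq C_kh$ for all $k$.
\end{Prop}

Several ingredients are borrowed. Integration in time is a standard device for fast diffusion \cite{HP}, and inequalities like \eqref{sigma} were studied by Baras--Pierre \cite{BP}. Passing to limit operators near an infimum is used for reaction--diffusion equations in \cite{BHR}. Condition \eqref{mean} is modeled on the stabilization criterion for the heat equation \cite{RE}. Theorem \ref{large} uses the Dirac method of Gromov--Lawson \cite{GL}. Theorem \ref{three} uses the level set method of Stern \cite{St} and Munteanu--Wang \cite{MW}; see also \cite{CL}.

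\subsection{Organization of the article}

Section \ref{prelim} contains barriers, the comparison principle and short-time existence. Section \ref{singular} proves Proposition \ref{average} and Theorem \ref{life}. Section \ref{conv} proves Proposition \ref{alt} and Theorems \ref{zero} and \ref{neg}. Section \ref{largesec} proves Theorems \ref{large} and \ref{three}.

\section{Preliminaries}\label{prelim}

Fix $K>0$ with $|R_{g_0}|\leq K$ and $\operatorname{Ric}_{g_0}\geq-K$. Put $\kappa=(n+2)/4$, so that
\[
\frac1N+\frac1\kappa=1,\qquad N(\kappa-1)=\kappa.
\]
For $g(t)=u^{N-1}g_0$, the flow \eqref{flow} is
\begin{equation}\label{pde}
\partial_tu^N=-\kappa Lu,\qquad\text{equivalently}\qquad\partial_tu^{N-1}=-\frac{Lu}u,
\end{equation}
with $u(0)=1$.

\subsection{Analytic preliminaries}

Let $\rho_x=(1+d(x,\cdot)^2)^{1/2}$. By Laplacian comparison, $|\nabla\rho_x|\leq1$ and $\Delta\rho_x\leq C_0(n,K)$ in the sense of upper barriers. Inequalities involving distance functions are meant in this sense. When we apply the maximum principle at a cut point, we replace the distance by a smooth upper barrier, as in Calabi's trick.

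\begin{Lem}\label{geomean}
If $W>0$, $0<\beta<1$, $\epsilon>0$ and $Z=W^\beta e^{\epsilon\rho_x}$, then
\[
\frac{LZ}Z\geq\beta\frac{LW}W-(1-\beta)K-aC_0\epsilon-\frac{a\epsilon^2}{1-\beta}.
\]
\end{Lem}
\begin{proof}
We have $LZ/Z=R_{g_0}-a\Delta\log Z-a|\nabla\log Z|^2$, and the same formula holds for $W$. By convexity, $|\nabla\log Z|^2\leq\beta|\nabla\log W|^2+\epsilon^2/(1-\beta)$.
\end{proof}

\begin{Lem}\label{local}
Let $W>0$ on $B(x,2)$ and let $s>0$. If $LW\geq s$, then $W(x)\geq c(n,K)s$. If $LW\geq sW^N$, then $\inf_{B(x,1)}W\leq C(n,K,s)$.
\end{Lem}
\begin{proof}
On $B(x,1)$ the function $\zeta=1-d(x,\cdot)^2$ satisfies $(-a\Delta+K)\zeta\leq C$. In the first case $(-a\Delta+K)W\geq s$, so $W\geq s\zeta/C$ by the maximum principle.

In the second case let $m=\inf_{B(x,1)}W$. Then $-a\Delta W\geq(sm^{N-1}-K)W$ on $B(x,1)$, so $sm^{N-1}-K\leq a\lambda_1(B(x,1))$. Cheng's eigenvalue comparison bounds the right side.
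\end{proof}

\subsection{Short-time existence}

\begin{Lem}\label{comp}
Let $u$ and $v$ be a smooth subsolution and a smooth supersolution of \eqref{pde} on $M\times[0,S]$, each bounded between positive constants. If $u\leq v$ at $t=0$, then $u\leq v$.
\end{Lem}
\begin{proof}
Let $y=(u-v)_+$ and $z=(u^N-v^N)_+$, so that $y\leq Cz$. Kato's inequality gives $\partial_tz\leq\kappa(a\Delta y+Ky)$ in distributions.

By \cite[Chapter I, Theorem 4.2]{SY} there is a smooth function $\rho\geq d(x_0,\cdot)$ with bounded gradient and bounded Laplacian. For large $A$ the function $\phi=e^{-A\rho}$ is integrable by volume comparison, and $|\nabla\phi|+|\Delta\phi|\leq C\phi$. Test the inequality with $\phi\,\chi(\rho/j)$, where $\chi$ is a cutoff, and let $j\to\infty$. This gives $\frac d{dt}\int z\phi\leq C\int z\phi$, so $z=0$.
\end{proof}

\begin{Prop}\label{short}
There is a unique maximal regular flow. It has $T\geq1/K$ and satisfies
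\begin{gather}
1-Kt\leq u^{N-1}\leq1+Kt,\label{bounds}\\
t^{1-\kappa}u\ \text{ is nonincreasing in }t,\qquad Lu\geq-u^N/t.\label{AB}
\end{gather}
If $T<\infty$, then $\inf_Mu(t)\to0$ as $t\to T$.
\end{Prop}
\begin{proof}
Consider any smooth initial value $u_0$ with $0<\alpha\leq u_0^{N-1}\leq\alpha'$. Exhaust $M$ by compact smooth domains and embed each in a closed manifold. Extend the metric to it. Extend $u_0$ and the potential $R_{g_0}$ in $L$ as functions obeying the same bounds.

On the closed manifold the maximum principle gives $\alpha-Kt\leq u^{N-1}\leq\alpha'+Kt$. By the Krylov--Safonov and Schauder estimates, the solution exists for $t<\alpha/K$, with local estimates independent of the exhaustion. A subsequence converges to a regular solution on $M\times[0,\alpha/K)$. It is unique by Lemma \ref{comp}, and comparison with functions of $t$ alone gives \eqref{bounds}.

If $T<\infty$, restarting at time $t$ shows that $\inf_Mu(t)^{N-1}\leq K(T-t)$.

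Finally we use the scaling argument of \cite{BC}. For $\lambda>1$ the function $\lambda^{1-\kappa}u(x,\lambda t)$ solves \eqref{pde} with initial value less than $1$, so it is at most $u$. This is the first statement of \eqref{AB}, and differentiating it gives the second.
\end{proof}

\section{The singular time}\label{singular}

\subsection{Singularities produce positive scalar curvature}

\begin{proof}[Proof of Proposition \ref{average}]
Fix $T'>T$ with $s<1/(2T')$. Constants $C$ may depend on $n,K,T,T'$, but not on $r$ or on the time $S$ chosen below.

\emph{Step 1: the time average.} Let $k(t)=(1-t/T')^{1-\kappa}$, so that $k(0)=1$ and $k'=(\kappa-1)k^N/T'$. For $S\in[T/2,T)$ define
\[
V=\frac1{T'}\int_0^Sk(t)u(t)\,dt,\qquad v=u(S).
\]
By \eqref{bounds} and $S\geq1/(2K)$, we have $C^{-1}\leq V\leq C$ and $v\leq C$. Integrating by parts in \eqref{pde} gives
\[
\kappa LV=\frac1{T'}\Big(1+\frac{\kappa-1}{T'}\int_0^S(ku)^N\,dt-k(S)v^N\Big).
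\]
Since $S<T'$, H\"older's inequality gives $\frac1{T'}\int_0^S(ku)^N\,dt\geq V^N$. With $A=k(T)/(\kappa T')$ we obtain
\begin{equation}\label{LV}
LV\geq\frac1{T'}\Big(\frac1\kappa+\frac{V^N}N\Big)-Av^N.
\end{equation}

\emph{Step 2: the error term.} Let $P_\tau=e^{a\tau\Delta}$ and $\phi=\int_0^\infty e^{-\tau}P_\tau(v^N)\,d\tau$. Then $0<\phi\leq C$ and $(1-a\Delta)\phi=v^N$. Hence $\phi$ is smooth and
\begin{equation}\label{Lphi}
L\phi\geq v^N-(K+1)\phi.
\end{equation}
We claim that, given $r$ and $\epsilon$, we can choose $S$ and $x$ so that $\phi\leq\epsilon$ on $B(x,r)$.

By \eqref{AB} we have $a\Delta v\leq Cv$. Thus $e^{C\tau}v$ is a positive supersolution of the heat equation, and $P_\tau v\leq e^{C\tau}v$. Let $\eta\in(0,1)$. For $y\in B(x,r)$ and $\eta\leq\tau\leq1/\eta$, the Li--Yau Harnack inequality \cite{LY} gives
\[
P_\tau v(y)\leq C(r,\eta)P_{2/\eta}v(x)\leq C'(r,\eta)v(x).
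\]
Since $v^N\leq Cv\leq C'$, it follows that
\[
\phi(y)\leq C(\eta+e^{-1/\eta})+C''(r,\eta)v(x).
\]
First choose $\eta$ small. Then choose $S$ and $x$ with $v(x)$ small, which is possible by Proposition \ref{short}. This proves the claim.

\emph{Step 3: normalization.} Let $\theta=(\kappa/N)^{1/N}$. By the weighted arithmetic--geometric mean inequality, $\kappa^{1/\kappa}N^{1/N}\leq2$. Therefore
\[
\theta\Big(\frac1\kappa+\frac{V^N}N\Big)=\frac{1+(\theta V)^N}{\kappa^{1/\kappa}N^{1/N}}\geq\frac{1+(\theta V)^N}2.
\]
Put $W=\theta(V+A\phi)$, so that $C^{-1}\leq W\leq C$. On $B(x,r)$, \eqref{LV} and \eqref{Lphi} give
\[
LW\geq\frac{1+(\theta V)^N}{2T'}-C\epsilon\geq\frac{1+W^N}{2T'}-C'\epsilon.
\]
For small $\epsilon$ this implies \eqref{sigma}.
\end{proof}

\subsection{Positive scalar curvature produces singularities}

\begin{Prop}\label{upper}
If \eqref{sigma} has positive solutions on balls of arbitrarily large radius, then $T\leq1/s$.
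\end{Prop}
\begin{proof}
Suppose $1/s<S<T$, and set $w(t)=\int_t^Su\,dt'$. On $M\times[0,1/s]$ the function $w$ lies between positive constants, and
\begin{equation}\label{dual}
\partial_tw=-u,\qquad\kappa Lw=u^N-u(S)^N<u^N.
\end{equation}
Let $W$ solve \eqref{sigma} on $B(x,r+3)$. Constants below do not depend on $r$, $x$ or $W$. By Lemma \ref{local}, $W\geq c$ on $\overline{B(x,r)}$, and $W(y)\leq C$ at some $y\in B(x,1)$.

We have $LW\geq sW$. By Lemma \ref{geomean} we can fix $\beta$ close to $1$, and then $\epsilon$ small, so that
\[
Z=AW^\beta e^{\epsilon(\rho_x-r)}
\]
satisfies $LZ\geq0$. Choose the constant $A$ with $Ac^\beta>\sup w$. Then $Z>w$ on $\partial B(x,r)$. Define
\[
\bar w=\frac{(1-st)^\kappa}{\kappa s}W+Z.
\]
This function satisfies
\[
\partial_t\bar w=-(1-st)^{\kappa-1}W,\qquad\kappa L\bar w\geq(1-st)^\kappa(1+W^N).
\]
We claim that $w<\bar w$ on $\overline{B(x,r)}\times[0,1/s]$.

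Suppose first that $Q=\max w/\bar w\geq1$ at $t=0$. The maximum is attained at an interior point. There $\kappa Lw\geq Q\kappa L\bar w\geq1=u^N$, contrary to \eqref{dual}. So the claim holds at $t=0$.

If it fails later, consider the first time at which $w$ touches $\bar w$. At the touching point, which is interior, we have $\partial_tw\geq\partial_t\bar w$ and $Lw\geq L\bar w$. The first inequality says $u\leq(1-st)^{\kappa-1}W$. The second then gives
\[
\kappa Lw\geq(1-st)^\kappa W^N\geq u^N,
\]
again contrary to \eqref{dual}. This proves the claim.

At $t=1/s$ we obtain $w(y,1/s)<Z(y)\leq Ce^{-\epsilon r}$. For large $r$ this contradicts the lower bound for $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{life}]
Part (2) follows from Propositions \ref{average} and \ref{upper}.

If $\tilde g=W^{N-1}g_0$ is as in (1), then $W\geq1$ and $LW\geq sW^N\geq\frac s2(1+W^N)$. Hence $T<\infty$. Conversely, if $T<\infty$, take $W$, $s$ and $C$ from Proposition \ref{average}. The metric $(CW)^{N-1}g_0$ dominates $g_0$ and has scalar curvature at least $sC^{1-N}$ on $B(x,r)$.
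\end{proof}

\begin{Cor}\label{decay}
If $M$ is noncompact and $\limsup_{x\to\infty}R_{g_0}\leq0$, then $T=\infty$.
\end{Cor}
\begin{proof}
Otherwise take $W$, $s$ and $C$ from Proposition \ref{average}. Given $\ell>2$, for large $r$ the ball $B(x,r)$ contains a closed ball $\overline{B(y,\ell)}$ on which $R_{g_0}\leq s/(2C)$. There $a\Delta W\leq-s/2$. On this ball $W+2C\rho_y/\ell$ has an interior minimum, at which $\Delta W\geq-2CC_0/\ell$. This is impossible for large $\ell$.
\end{proof}

\section{Convergence of the Yamabe flow}\label{conv}

In both cases we use the integrated form of \eqref{pde},
\begin{equation}\label{int}
\kappa L\int_0^tu\,dt'=1-u(t)^N.
\end{equation}

\subsection{Scalar flat limits}

\begin{proof}[Proof of Theorem \ref{zero}]
If $Lh=0$ and $h$ lies between positive constants, Lemma \ref{comp} gives $h/\sup h\leq u\leq h/\inf h$. Hence $T=\infty$ and the flow is bounded. Conversely, suppose the flow is immortal and bounded above and below. By \eqref{int}, any weak limit of $\frac1t\int_0^tu$ as $t\to\infty$ solves $Lh=0$, and it is smooth by elliptic regularity. This proves (1). It also shows that a uniform limit of the flow is scalar flat.

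For (2) we may therefore assume $Lh=0$. Write $\Delta_\infty=\Delta_{g_\infty}$ and $v=u/h$. Then $v$ lies between positive constants and
\[
\partial_tv^N=\kappa a\Delta_\infty v,\qquad v(0)^N=h^{-N}=:1+f.
\]
Let $\Xi=h^{-1/2}e^{\rho_x}$. Since $-a\Delta_\infty\Xi=h^{-N}L(h\Xi)$, Lemma \ref{geomean} gives $\Delta_\infty\Xi\leq C\Xi$. Also $\Xi$ is proper. The barriers $\epsilon e^{C't}\Xi$ thus give the maximum principle for bounded solutions of $\partial_ty\leq p\Delta_\infty y$, for any bounded coefficient $p\geq0$. In particular, bounded solutions of the heat equation of $g_\infty$ are unique.

Write $\mathcal A_\tau=\frac1\tau\int_0^\tau e^{t\Delta_\infty}dt$, so that \eqref{mean} says $\|\mathcal A_\tau f\|_\infty\to0$. Put
\[
z(t)=\kappa a\int_0^t(v-1)\,dt',\qquad\text{so that}\qquad\Delta_\infty z=v^N-1-f.
\]
By uniqueness for the heat equation, $\mathcal A_\tau\Delta_\infty z=(e^{\tau\Delta_\infty}z-z)/\tau$. Hence
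\[
\|\mathcal A_\tau f\|_\infty\leq\|v(t)^N-1\|_\infty+\frac2\tau\|z(t)\|_\infty.
\]
If $v\to1$ uniformly, we get \eqref{mean} by letting first $\tau\to\infty$ and then $t\to\infty$.

Now assume \eqref{mean}. Given $\epsilon>0$, fix $\tau$ so that $e=\mathcal A_\tau f$ satisfies $|e|\leq\epsilon$. The bounded function $\phi=\int_0^\tau(1-t/\tau)e^{t\Delta_\infty}f\,dt$ solves $\Delta_\infty\phi=e-f$. So $y=z-\phi$ satisfies $\Delta_\infty y=v^N-1-e$, and therefore
\[
\partial_ty=p\,(\Delta_\infty y+e),\qquad p=\kappa a\,\frac{v-1}{v^N-1}\in(0,\kappa a].
\]
The maximum principle gives $|y|\leq\|\phi\|_\infty+\kappa a\epsilon t$. Since $\epsilon$ is arbitrary, $z(t)/t\to0$ uniformly.

Thus, for each $\lambda>1$, the average of $v$ over $[t,\lambda t]$ tends to $1$ uniformly. By \eqref{AB} this average lies between $\lambda^{1-\kappa}v(\lambda t)$ and $\lambda^{\kappa-1}v(t)$. Letting $\lambda\to1$ shows that $v\to1$ uniformly.
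\end{proof}

\subsection{Limits of negative scalar curvature}

From now on $M$ has bounded geometry. Every sequence of base points then has a subsequence that defines a limit. Limits have bounded geometry, and a limit of a limit of $M$ is a limit of $M$.

\begin{proof}[Proof of Proposition \ref{alt}]
For $0<\epsilon<1$ consider the equation
\[
LU+U^N=\epsilon.
\]
The constant $\epsilon/(K+1)$ is a subsolution, and the constant $(K+1)^{\kappa-1}$ is a supersolution. Solving on an exhaustion gives a smooth solution $U_\epsilon$ on $M$ between these constants. Let $m_\epsilon=\inf U_\epsilon$. If $m_\epsilon$ stayed away from zero along a sequence $\epsilon\to0$, a limit of $U_\epsilon$ would give the metric in Theorem \ref{neg}(b). Hence $m_\epsilon\to0$.

Put $h_\epsilon=U_\epsilon/m_\epsilon\geq1$, and choose $x_\epsilon$ with $h_\epsilon(x_\epsilon)\leq2$. Then
\[
Lh_\epsilon=\frac\epsilon{m_\epsilon}-m_\epsilon^{N-1}h_\epsilon^N,\qquad0<\frac\epsilon{m_\epsilon}\leq K+1.
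\]
Since $m_\epsilon h_\epsilon$ is bounded, we have $|\Delta h_\epsilon|\leq Ch_\epsilon$. The Harnack inequality then bounds $h_\epsilon$ on $B(x_\epsilon,r)$ for each $r$, independently of $\epsilon$. By elliptic estimates, a subsequence of $(M,g_0,x_\epsilon,h_\epsilon)$ converges smoothly. The limit function satisfies $h\geq1$ and $L_gh=b$ for a constant $b\geq0$. The Harnack and Schauder estimates on unit balls give $|\nabla^kh|\leq C_kh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
Assume (a), so that $t^{1-\kappa}u$ converges uniformly to a function $U$ lying between positive constants. Dividing \eqref{int} by $t^\kappa$ and letting $t\to\infty$ gives $LU=-U^N$. This is (b).

Assume (b), and let $g_\infty$ be such a metric, with $C^{-1}g_\infty\leq g_0\leq Cg_\infty$. The families $(t+C^{\pm1})g_\infty$ are Yamabe flows. Lemma \ref{comp} gives the stated bounds, and hence (a) and the uniqueness of $g_\infty$.

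Proposition \ref{alt} shows that (c) implies (b). Finally assume (b), and let $(X,g)$ be a limit. By elliptic estimates $g_\infty$ subconverges to a metric $\hat g\in[g]$ of bounded geometry, uniformly equivalent to $g$, with $R_{\hat g}=-1$. Suppose $v^{N-1}\hat g\geq g$ has nonnegative scalar curvature. Then $\inf v>0$ and $a\Delta_{\hat g}v\leq-v$. This contradicts the Omori--Yau maximum principle, so (c) holds.
\end{proof}

\section{The Yamabe flow on large manifolds}\label{largesec}

\subsection{Hypereuclidean manifolds}

We use the Callias index theorem in the following form \cite{An,Ra}. Let $Y$ be a complete spin manifold of odd dimension with Dirac operator $D$. Let $\Phi$ be a bounded smooth function on $Y$ with values in Hermitian matrices. Assume that $d\Phi\to0$ at infinity and that $\Phi^2$ is uniformly positive outside a compact subset of the interior of a compact smooth domain $\Omega$. Then $D+i\Phi$ is Fredholm on $L^2$, with index
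\[
\pm\int_{\partial\Omega}\hat A(\partial\Omega)\operatorname{ch}(E_+),
\]
where $E_+$ is the positive eigenbundle of $\Phi$.

The next lemma allows a weight that degenerates at infinity. We need this because the function $h$ of Proposition \ref{alt} may be unbounded.

\begin{Lem}\label{dirac}
Let $(X^n,\tilde g)$ be complete and spin. Let $F:X\to\mb R^n$ be smooth, proper and of nonzero degree. Suppose $|dF|^2\leq\omega$, where $\omega$ is continuous and $0<\omega\leq1$. Then there is no $c>0$ such that all compactly supported smooth spinors satisfy
\begin{equation}\label{gap}
\int|D\psi|^2\geq c\int\omega|\psi|^2.
\end{equation}
\end{Lem}
\begin{proof}
Suppose \eqref{gap} holds, and let $\delta,\eta>0$ be small. If $n$ is odd, put $Y=X$ and $F'=F$. If $n$ is even, put $Y=X\times\mb R$ and $F'(x,z)=(F(x),\eta z)$. In the second case $\|D_Y\psi\|^2=\|D_X\psi\|^2+\|\partial_z\psi\|^2$. So in both cases \eqref{gap} holds on $Y$, and $F'$ is proper with the same degree as $F$.

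Let $m=\dim Y$, and let $\gamma_1,\dots,\gamma_m$ be Hermitian generators of an irreducible Clifford module. Set
\[
\Theta=\frac{F'}{\sqrt{1+|F'|^2}},\qquad\Phi=\delta\sum_i\Theta^i\gamma_i.
\]
Then $\Phi^2=\delta^2|\Theta|^2$ and $|d\Theta|\leq(\sqrt\omega+\eta)(1+|F'|^2)^{-1/2}$. Expanding the square gives, with $C=C(n)$,
\begin{equation}\label{square}
\|(D\pm i\Phi)\psi\|^2\geq\int\big(c\omega+\delta^2|\Theta|^2-C\delta|d\Theta|\big)|\psi|^2.
\end{equation}
Take $\eta=\delta/(8C)$, and fix $r_0\geq1$ with $C^2\leq cr_0^2$. Where $|F'|\geq r_0$ we have $|\Theta|^2\geq1/2$ and
\[
C\delta|d\Theta|\leq\frac{C\delta\sqrt\omega}{r_0}+\frac{\delta^2}8\leq c\omega+\frac{3\delta^2}8.
\]
So the bracket in \eqref{square} is at least $\delta^2/8$ there. Where $|F'|\leq r_0$, we have $\omega\geq\omega_0:=\min_{\{|F|\leq r_0\}}\omega>0$. For small $\delta$ the bracket is then at least $c\omega_0/2$.

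Compactly supported spinors form a core, since $Y$ is complete. Thus neither $D+i\Phi$ nor its adjoint has a kernel, and the index is zero.

On the other hand, $E_+$ is the pullback by $F'/|F'|$ of a half-spinor bundle on $S^{m-1}$. The top Chern character of that bundle integrates to $\pm1$. The $\hat A$-genus of $\partial\Omega$ vanishes because $\partial\Omega$ bounds. So the index is $\pm\deg F\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $(X,g)$ be the limit along a sequence $x_j$. Its compact domains embed in $M$, so its first two Stiefel--Whitney classes vanish and $X$ is spin. The maps $F_{x_j}$ subconverge to a proper Lipschitz map $X\to\mb R^n$. Their degrees can be computed on a ball of fixed radius, so the limit has nonzero degree. After smoothing and scaling we have a smooth proper map $F:X\to\mb R^n$ of nonzero degree with $|dF|_g\leq1$.

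(1) Suppose $T<\infty$. Proposition \ref{average} gives functions $0<W_j\leq C$ with $LW_j\geq s$ on $B(x_j,j)$. Choose smooth domains with $B(x_j,j-1)\subset\Omega_j\Subset B(x_j,j)$. Since $W_j$ is a positive strict supersolution, we can solve $LV_j=s$ in $\Omega_j$ with zero boundary values, and $0<V_j\leq W_j$. By Lemma \ref{local}, $V_j\geq c$ on $B(x_j,j-3)$.

In a limit $(X,g)$ we obtain a smooth function $V$ with $c\leq V\leq C$ and $L_gV=s$. The metric $V^{N-1}g$ is uniformly equivalent to $g$ and has uniformly positive scalar curvature. The Lichnerowicz formula gives \eqref{gap} with $\omega=1$. This contradicts Lemma \ref{dirac}, applied to a small multiple of $F$.

(2) Suppose the conclusion fails. By Theorem \ref{neg} we may take $(X,g)$ and $h$ from Proposition \ref{alt}. The metric $\tilde g=h^{N-1}g$ is complete, with $R_{\tilde g}\geq0$. With $\omega=h^{1-N}\leq1$ we have $|dF|^2_{\tilde g}\leq\omega$. Below, balls refer to $g$, while spinors, norms and integrals refer to $\tilde g$.

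We claim that there are $r,c>0$ such that
\begin{equation}\label{coercive}
\int_{B(x,r)}|\nabla\psi|^2\geq c\int_{B(x,1)}\omega|\psi|^2
\end{equation}
for all $x\in X$ and all smooth spinors $\psi$. Both sides scale in the same way when $h$ is multiplied by a constant. So if the claim fails, there are points $y_j$ and spinors $\psi_j$ such that, after replacing $h$ by $h/h(y_j)$,
\[
\int_{B(y_j,j)}|\nabla\psi_j|^2\to0,\qquad\int_{B(y_j,1)}\omega|\psi_j|^2=1.
\]
Since $|\nabla^kh|\leq C_kh$, a subsequence of $(X,g,y_j,h/h(y_j))$ converges smoothly to some $(X',g',y',h')$ with $h'>0$. Here $(X',g')$ is a limit of $M$.

By the Kato and Poincar\'e inequalities, $|\psi_j|$ subconverges in $H^1_{\mathrm{loc}}$ to a nonzero constant. On any small contractible ball in $X'$ we can trivialize the spinor bundles. There $\psi_j$ subconverges to a nonzero parallel spinor for $(h')^{N-1}g'$. A metric with a nonzero parallel spinor is Ricci flat. So $(h')^{N-1}g'$ is Ricci flat everywhere, contrary to hypothesis. This proves \eqref{coercive}.

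Sum \eqref{coercive} over a maximal $1$-separated subset of $X$. The balls $B(x,r)$ have bounded overlap, so the Lichnerowicz formula gives
\[
\int|D\psi|^2\geq\int|\nabla\psi|^2\geq c'\int\omega|\psi|^2
\]
for compactly supported $\psi$. This contradicts Lemma \ref{dirac}.

(3) Suppose $g(t)/t$ converges uniformly, and let $(X,g)$ be a limit. As in the proof of Theorem \ref{neg}, $[g]$ contains a metric $\hat g$ uniformly equivalent to $g$ with $R_{\hat g}=-1$. Its volume growth is subexponential, so the spectrum of $-\Delta_{\hat g}$ contains $0$. Hence the quadratic form of $L_{\hat g}=-a\Delta_{\hat g}-1$ takes negative values on compactly supported functions. By conformal covariance, $[g]$ contains no scalar flat metric, and in particular no Ricci flat one.
\end{proof}

\subsection{Dimension three}

\begin{proof}[Proof of Theorem \ref{three}]
Suppose the conclusion fails, and take $(X,g)$ and $h$ from Proposition \ref{alt}. The metric $\tilde g=h^4g$ is complete, with $R_{\tilde g}\geq0$. Uniform contractibility passes to limits, so $X$ is contractible. In particular it has one end and $b_1(X)=0$. The isoperimetric inequality implies the Sobolev inequalities
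\begin{equation}\label{sob}
\|\phi\|_{L^{pd/(d-p)}(g)}\leq C\|\nabla\phi\|_{L^p(g)},\qquad p=2,3,
\end{equation}
for compactly supported $\phi$, and these also pass to $X$. We will contradict the case $p=3$.

\emph{Step 1: the Green's function.} Since $h\geq1$,
\[
\int|\nabla\phi|^2_{\tilde g}\,dV_{\tilde g}=\int h^2|\nabla\phi|_g^2\,dV_g\geq\int|\nabla\phi|_g^2\,dV_g.
\]
Let $G_j$ be the Dirichlet Green's functions of $\tilde g$ on an exhaustion, with a fixed pole. Each $\min(G_j,1)$ has $\tilde g$-energy $1$. By \eqref{sob}, the $G_j$ increase to a finite minimal Green's function $G$, and $\min(G,1)\in L^{2d/(d-2)}(g)$.

Away from the pole, $\operatorname{div}_g(h^2\nabla G)=0$, and $\log h$ has bounded derivatives. So the Harnack and gradient estimates hold uniformly on unit $g$-balls far from the pole. Hence $G\to0$ at infinity, and
\[
q:=|\nabla G|_{\tilde g}\leq|\nabla G|_g\leq CG\qquad\text{on }\{G\leq2\}.
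\]
From here on all quantities refer to $\tilde g$. For regular values $t$, let $E(t)=\int_{\{G=t\}}q^2$. Since $\int_{\{G=t\}}q=1$, we have
\begin{equation}\label{lin}
E(t)\leq Ct\qquad(t\leq2).
\end{equation}

\emph{Step 2: the level set inequality.} The level sets of $G$ are compact. They are connected, because $X$ has one end and $b_1=0$ \cite[Lemma 2.3]{MW}. Let $\mathcal K$ denote the Gauss curvature of a regular level set. The Bochner formula, the Gauss equation and the refined Kato inequality give there
\[
\Delta q=\frac{|\nabla^2G|^2}{2q}+\Big(\frac{R_{\tilde g}}2-\mathcal K\Big)q\geq\frac34\frac{|\nabla q|^2}q-\mathcal Kq.
\]
Let $0\leq\varphi\in C_c^\infty(0,\infty)$. Integrate against $\varphi(G)$, and use the coarea formula and Gauss--Bonnet:
\begin{equation}\label{stern}
\int_0^\infty\varphi''E\,dt\geq\frac34\int_{\{q>0\}}\varphi(G)\frac{|\nabla q|^2}q-4\pi\int_0^\infty\varphi\,dt.
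\end{equation}
Critical values are handled as in \cite{St}. One replaces $q$ by $q_\delta=\sqrt{q^2+\delta}$, and uses $\Delta q_\delta\geq-Cq$ over an open set of levels of small measure that contains the critical values. One then lets $\delta$, and afterwards this measure, tend to zero.

Now insert
\[
\frac{|\nabla q|^2}q\geq\frac{2\langle\nabla q,\nabla G\rangle}G-\frac{q^3}{G^2}
\]
into \eqref{stern}. Integrating by parts, and using that $G$ is harmonic, gives
\begin{equation}\label{ode}
-\int_0^\infty(\mathcal P\varphi)E\,dt\leq4\pi\int_0^\infty\varphi\,dt,\qquad\mathcal P\varphi=\varphi''+\frac3{2t}\varphi'-\frac3{4t^2}\varphi.
\end{equation}

\emph{Step 3: conformal parabolicity.} For $0<\epsilon<1/2$ let
\[
\varphi_\epsilon(t)=\frac{t^{1/2}}{\epsilon^{3/2}+t^{3/2}}.
\]
As a function of $\log t$, the function $\log\varphi_\epsilon$ is concave, with slope $\beta\in[-1,1/2]$. Hence
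\[
\frac{t^2\mathcal P\varphi_\epsilon}{\varphi_\epsilon}\leq\beta^2+\frac\beta2-\frac34\leq-\frac14.
\]
Apply \eqref{ode} to $\varphi_\epsilon$, cut off on the intervals $[\eta,2\eta]$ and $[1,2]$. By \eqref{lin}, the first cutoff contributes at most $C(\epsilon)\eta^{1/2}$. The second contributes at most a constant independent of $\epsilon$. Let $\eta\to0$. Since $\varphi_\epsilon\geq1/(2t)$ for $t\geq\epsilon$, and $\int_0^2\varphi_\epsilon\,dt\leq C\log(1/\epsilon)$, we obtain
\[
\int_{\{\epsilon<G<1\}}|\nabla\log G|^3=\int_\epsilon^1\frac{E(t)}{t^3}\,dt\leq C\log\frac1\epsilon.
\]
The compactly supported Lipschitz functions
\[
\phi_\epsilon=\min\Big\{1,\frac{\log_+(G/\epsilon)}{\log(1/\epsilon)}\Big\}
\]
equal $1$ on $\{G\geq1\}$ and satisfy $\int|\nabla\phi_\epsilon|^3\leq C\log^{-2}(1/\epsilon)\to0$. In dimension three this integral is conformally invariant, so it has the same value for $g$. This contradicts \eqref{sob} with $p=3$.
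\end{proof}

\end{document}
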